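\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem{corABC}[thmABC]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\lri}{\mathfrak{o}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
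\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{Harish-Chandra theory for groups over finite local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Mackey formula for the Harish-Chandra functors of Crisp, Meir and Onn. It holds for every linear algebraic group over a finite field, and in particular for every reductive group over a finite local ring, with no restriction on the rank, the level or the characteristic. Hence every irreducible representation has a unique cuspidal support. For the general linear groups over such a ring we show that the representations form a positive self-adjoint Hopf algebra, and we extend Green's parametrisation and degree formula to this setting.
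\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a finite group $G$ write $\Rep(G)$ for the category of its finite-dimensional complex representations, $\Irr(G)$ for the irreducible ones up to isomorphism, and
\[
\zeta_G(s)=\sum_{\pi\in\Irr(G)}(\dim\pi)^{-s}
\]
for its representation zeta function. Let $\lri$ be a compact discrete valuation ring whose residue field $k$ has cardinality $q$ and characteristic $p$, and let $\lri_\ell$ be its quotient of length $\ell$. If $\cG$ is a reductive group scheme over $\lri$, the groups $\cG(\lri_\ell)$ carry all continuous irreducible representations of $\cG(\lri)$. They therefore govern the local factors of the representation zeta functions of arithmetic groups \cite{LL}.

For $\ell=1$ the representation theory is organised by Harish-Chandra induction, which reduces it to the cuspidal representations of Levi subgroups. For $\GL_n(k)$ this leads to Green's parametrisation \cite{Green} and to Zelevinsky's Hopf algebra \cite{Zel}. For $\ell>1$ the known constructions concern special families, such as the regular representations \cite{Hill,KOS,SS} and the generic Deligne--Lusztig representations \cite{Lus}, or groups of small rank. Type $A_2$ was treated by Avni, Klopsch, Onn and Voll \cite{AKOV} in characteristic zero, and by Onn, Prasad and Singla \cite{OPS} for all $\lri$ with $p>3$. The latter authors express each piece of the zeta function through a group of smaller dimension, and they point out the value that a general reduction of this kind would have. This paper gives two such reductions, valid for all groups and all $p$: one to cuspidal representations of Levi subgroups, and one to reductive groups over $k$.

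\smallskip

Ordinary parabolic induction for $\cG(\lri_\ell)$ produces representations that are too large, since the double cosets of parabolic subgroups are no longer indexed by the Weyl group. Building on work of Dat \cite{Dat}, Crisp, Meir and Onn \cite{CMO1} proposed a replacement. We define it for an arbitrary linear algebraic group $\bG$ over $k$, writing $G=\bG(k)$. A cocharacter $\mu$ of $\bG$ over $k$ determines its centraliser $\bL_\mu$, called a \emph{Levi subgroup}, and the unipotent subgroups $\bU_\mu$ and $\bV_\mu=\bU_{-\mu}$ contracted by $\mu$ and by $-\mu$. Let $e_S$ be the averaging idempotent of a finite group $S$. Put
\[
r_\mu\colon\Rep(G)\longrightarrow\Rep(L_\mu),\qquad r_\mu\pi=e_{U_\mu}e_{V_\mu}\pi,
\]
and let $i_\mu$ be the adjoint functor. For connected reductive $\bG$ these are the usual Harish-Chandra functors \cite{HL}.

This setting includes groups over rings. Let $R$ be a finite commutative local ring with residue field $k$, for instance $\lri_\ell$, and let $\cG$ be a smooth affine group scheme over $R$. By Greenberg's construction \cite{Gre}, $\cG(R)=\bG(k)$ for a linear algebraic group $\bG$ over $k$, in general far from reductive. Through Teichm\"uller representatives a cocharacter of $\cG$ gives one of $\bG$, and $L_\mu,U_\mu,V_\mu$ are the $R$-points of the corresponding subgroup schemes. Our main result is the Mackey formula.

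\begin{thmABC}\label{thm:mackey}
Let $\bG$ be a linear algebraic group over a finite field, and let $\mu,\nu$ be cocharacters of $\bG$. Let $\mathcal S$ be the set of $g\in G$ such that ${}^g\mu$ commutes with $\nu$. Then for every representation $\sigma$ of $L_\mu$,
\[
r_\nu\, i_\mu\,\sigma\;\cong\bigoplus_{g\in L_\nu\backslash\mathcal S/L_\mu} i_{{}^g\mu}\,r_\nu({}^g\sigma).
\]
On the right, $r_\nu$ is formed in ${}^g\bL_\mu$ and $i_{{}^g\mu}$ is formed in $\bL_\nu$.
\end{thmABC}

For a reductive group over $R$ the index set is the same as over $k$; see Lemma~\ref{lem:pairs}. Formulae of this type were known for the Siegel Levi subgroup of $\Sp_4(\lri_2)$ \cite{CMO1} and for the principal series of $\GL_n(R)$ \cite{CMO2}. The paper \cite{CMO1} also obtains unique cuspidal support for Iwahori subgroups of general linear groups. Other induction procedures for $\GL_n(\lri_\ell)$ are studied in the recent preprints \cite{Chen,Dagar}.

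Call $\pi\in\Irr(G)$ \emph{cuspidal} if $r_\mu\pi=0$ for every non-central $\mu$. A \emph{cuspidal pair} consists of a Levi subgroup $\bL$ and a cuspidal $\sigma\in\Irr(L)$.

\begin{corABC}\label{cor:support}
Let $\bG$ be connected. Up to isomorphism, $i_\mu\sigma$ depends only on $\bL=\bL_\mu$ and $\sigma$; denote it by $i_L^G\sigma$. Every irreducible representation of $G$ occurs in $i_L^G\sigma$ for a cuspidal pair $(\bL,\sigma)$, and this pair is unique up to $G$-conjugacy. Moreover,
\[
\dim\End_G(i_L^G\sigma)=[N_G(\bL,\sigma):L].
\]
\end{corABC}

Now let $G_n=\GL_n(R)$, and let $\cR=\bigoplus_{n\ge0}\cR_n$, where $\cR_n$ is the Grothendieck group of $\Rep(G_n)$. The functors attached to $G_a\times G_b\subset G_{a+b}$ give $\cR$ a product $\circ$ and a coproduct. For $R=\lri_\ell$ this structure was studied in \cite{CMO3}. There it is shown that $\cR$ contains a large positive self-adjoint Hopf algebra (PSH-algebra), and the Hopf axiom for $\cR$ itself is left open.

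\begin{thmABC}\label{thm:psh}
For every finite commutative local ring $R$, the algebra $\cR$ is a PSH-algebra. It is a tensor product of copies of the ring of symmetric functions, one for each cuspidal representation $\rho$ of each group $G_{n_\rho}$, $n_\rho\geq1$. Consequently $\Irr(\GL_n(R))$ is parametrised by the partition-valued functions $\rho\mapsto\lambda(\rho)$ with $\sum_\rho n_\rho|\lambda(\rho)|=n$.
\end{thmABC}

The proof of Theorem~\ref{thm:mackey} rests on the second reduction. For a subgroup $\bG_t$ we write $\bH_t$ for its unipotent radical and $\bar G_t=G_t/H_t$.

\begin{thmABC}\label{thm:reduction}
Let $\bG$ be a linear algebraic group over $k$. There are finitely many closed subgroups $\bG_t$ and $G_t$-invariant representations $\theta_t\in\Irr(H_t)$ with the following properties.
\begin{enumerate}
\item Induction is an equivalence from the product of the categories of $\theta_t$-isotypic representations of the groups $G_t$ to $\Rep(G)$. Hence
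\[
\zeta_G(s)=\sum_t\big([G:G_t]\dim\theta_t\big)^{-s}\,\zeta_{\bar G_t,\alpha_t}(s),
\]
where the last factor counts the irreducible projective representations of $\bar G_t$ for a cocycle $\alpha_t$.
\item The class of $\alpha_t$ is trivial on the $k$-points of the identity component.
\item For every cocharacter $\mu$ of $\bG_t$, this equivalence carries Harish-Chandra induction for $(\bar G_t,\alpha_t)$ to $i_\mu$.
\end{enumerate}
For $G=\GL_n(R)$ one can take every $G_t$ to be the unit group of a subalgebra of $\Mat_n(R)$. Then $\alpha_t$ is trivial, and $\bar G_t$ is a product of general linear groups over finite extensions of $k$.
\end{thmABC}

For general linear groups this determines every character degree from cuspidal data. For a partition $\lambda$ let $n(\lambda)=\sum_i(i-1)\lambda_i$, and let $h(x)$ be the hook length of a box $x\in\lambda$.

\begin{thmABC}\label{thm:degrees}
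Let $R$ be a finite commutative local ring with residue field of cardinality $q$.
\begin{enumerate}
\item To each pair of irreducible representations $\pi,\pi'$ of groups $G_a,G_b$ one can attach an integer $\delta(\pi,\pi')$ such that, for all $\pi_j\in\Irr(G_{n_j})$ and $n=\sum_jn_j$,
\[
\frac{|G_n|}{\dim(\pi_1\circ\cdots\circ\pi_r)}=q^{\sum_{i<j}\delta(\pi_i,\pi_j)}\prod_j\frac{|G_{n_j}|}{\dim\pi_j}.
\]
\item If $\rho\in\Irr(G_n)$ is cuspidal, then $|G_n|/\dim\rho=q^{a(\rho)}(Q_\rho-1)$, where $a(\rho)$ is an integer and $Q_\rho=q^f$ with $f\mid n$. The two constituents of $\rho\circ\rho$ have degrees in the ratio $1:Q_\rho$.
\item Normalise Theorem~\ref{thm:psh} so that the partition $(2)$ labels the smaller constituent of $\rho\circ\rho$. Let $\pi_\lambda\in\Irr(G_n)$ have parameter $\lambda$, and let $\rho_1,\dots,\rho_r$ list each $\rho$ exactly $|\lambda(\rho)|$ times. Then
\[
\frac{|G_n|}{\dim\pi_\lambda}=q^{\sum_ia(\rho_i)+\sum_{i<j}\delta(\rho_i,\rho_j)}\prod_\rho Q_\rho^{-n(\lambda(\rho))}\prod_{x\in\lambda(\rho)}\big(Q_\rho^{h(x)}-1\big).
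\]
\end{enumerate}
\end{thmABC}

For $R=k$ one has $Q_\rho=q^{n_\rho}$, $a(\rho)=\binom{n_\rho}{2}$ and $\delta(\rho,\rho')=n_\rho n_{\rho'}$, and (3) is Green's formula. We do not classify the cuspidal representations for general $R$, and we do not compute the invariants $a$, $Q$ and $\delta$.

\smallskip

The passage to iterated stabilisers in Theorem~\ref{thm:reduction} is Boyarchenko's reduction process for unipotent groups \cite{Boy}, which Deshpande \cite{Des} carried over to groups that are not unipotent. Its version for rings is modelled on Halasi's work on algebra groups \cite{Hal}. The compatibility of $r_\mu$ with Clifford theory goes back to \cite{CMO1}. The new point is that the process can be run for all cocharacters at once, and that at its end the unipotent radicals of all parabolic subgroups lift coherently to the resulting central extension. No orbit method is used, which is why small primes cause no difficulty.

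\subsection{Organisation of the paper}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:consequences} deduces Corollary~\ref{cor:support} and Theorem~\ref{thm:psh} from Theorem~\ref{thm:mackey}. Section~\ref{sec:clifford} shows that the Mackey formula passes through one step of Clifford theory, and Section~\ref{sec:heis} proves it in the terminal case. Section~\ref{sec:reduction} shows that the terminal case is always reached, which proves Theorems~\ref{thm:mackey} and~\ref{thm:reduction}. Section~\ref{sec:GL} gives an elementary version of this step for unit groups of rings and proves Theorem~\ref{thm:degrees}.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Cocharacters}
Algebraic groups are smooth and linear, but need not be connected. They, their subgroups and their cocharacters are defined over $k$. Boldface letters denote algebraic groups and plain letters their $k$-points. As in \cite{Boy}, we replace all groups by their perfections. This changes neither the groups of points nor the closed subgroups. A cocharacter of the perfection becomes an ordinary one after multiplication by a power of $p$, which does not affect $\bL_\mu$, $\bU_\mu$ or $\bV_\mu$.

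Let $\bH$ be the unipotent radical of $\bG^\circ$, let $G^\circ=\bG^\circ(k)$, and denote images in $\bG/\bH$ by a bar. Put $\bP_\mu=\bL_\mu\ltimes\bU_\mu$. We use the following standard facts; see \cite[\S2.1]{CGP} and \cite[\S20]{Borel}, together with Lang's theorem.
\begin{itemize}
\item[(P1)] The group $\bU_\mu$ is connected and unipotent, and $\bL_\mu$ is connected if $\bG$ is. The unipotent radical of $\bL_\mu$ is $\bH\cap\bL_\mu$. The formation of $L_\mu$ and $U_\mu$ commutes with passing to closed subgroups normalised by $\mu$, and to quotients by connected normal unipotent subgroups.
\item[(P2)] Let $\bN$ be a connected unipotent subgroup normalised by $\mu$. Its intersections $\bN_+,\bN_0,\bN_-$ with $\bU_\mu,\bL_\mu,\bV_\mu$ are connected. The product map $\bN_+\times\bN_0\times\bN_-\to\bN$ is an isomorphism of varieties, in any order of the factors.
\item[(P3)] The maximal split tori of $\bG$ are conjugate under $G^\circ$ and map onto those of $\bar\bG$. The group $\bar\bP_\mu^\circ$ is parabolic in $\bar\bG^\circ$, and any two parabolic subgroups contain a common maximal split torus. The Sylow $p$-subgroups of $\bar G^\circ$ are of the form $\bar U_\mu$.
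\end{itemize}

For a subgroup $K\le H$ and a given $\mu$ we define $K_+,K_0,K_-$ in the same way. We call $K$ \emph{decomposed} if $K=K_+K_0K_-$ for every $\mu$. By the uniqueness in (P2), if two subgroups of $H$ factor in this way for a given $\mu$, so does their intersection.

If $\mu$ and $\nu$ commute, then applying (P1) twice gives
\begin{equation}\label{eq:intersection}
P_\mu\cap P_\nu=(L_\mu\cap L_\nu)(L_\mu\cap U_\nu)(U_\mu\cap L_\nu)(U_\mu\cap U_\nu),
\end{equation}
and each intersection in this formula maps onto the corresponding intersection in $\bar G$.

\begin{lemma}\label{lem:pairs}
Let $\mu,\nu$ be cocharacters. There are $x\in HP_\mu$ and $y\in HP_\nu$ such that ${}^x\mu$ and ${}^y\nu$ commute, and any two commuting pairs obtained in this way are conjugate under $HP_\mu\cap HP_\nu$. Consequently the natural map $L_\nu\backslash\mathcal S/L_\mu\to\bar P_\nu\backslash\bar G/\bar P_\mu$ is a bijection.
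\end{lemma}

\begin{proof}
By (P3), the group $\mathbf D=\bH\bP_\mu\cap\bH\bP_\nu$ contains a maximal split torus $\mathbf T$ of $\bG$. We can conjugate $\mu$ into $\mathbf T$ inside $HP_\mu$, and $\nu$ inside $HP_\nu$. This proves existence.

A commuting pair $({}^x\mu,{}^y\nu)$ generates a split torus of $\mathbf D$, so after conjugation by $D$ it lies in $\mathbf T$. The image of ${}^x\mu$ in $\bH\bP_\mu/\bH\bU_\mu$ does not depend on $x$, because $\mu$ is central in $\bL_\mu$. Since $\mathbf T$ injects into this quotient, ${}^x\mu$ is now determined. The same applies to ${}^y\nu$. For the last assertion, note that the two sets of double cosets classify the $G$-orbits of commuting pairs $({}^g\mu,{}^h\nu)$ and of pairs $(gHP_\mu,hHP_\nu)$, respectively.
\end{proof}

\subsection{The functors}
Representations are taken to be unitary, and $\langle\pi,\pi'\rangle=\dim\Hom(\pi,\pi')$. Let $\nu$ be a cocharacter of $\bL_\mu$, and let $\xi=m\mu+\nu$ with $m$ large. Then $L_\xi=L_\mu\cap L_\nu$ and $U_\xi=U_\mu(L_\mu\cap U_\nu)$, and likewise for $V_\xi$. As $L_\mu$ commutes with $e_{U_\mu}$ and $e_{V_\mu}$, we obtain \emph{transitivity}: $r_\xi=r_\nu r_\mu$.

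\begin{remark}
If $K$ is a decomposed normal subgroup of $G$, then $e_{K_0}e_{U_\mu}e_{V_\mu}=e_{U_\mu}e_Ke_{V_\mu}$. So $(r_\mu\pi)^{K_0}=r_\mu(\pi^K)$, and both functors commute with inflation. Theorem~\ref{thm:mackey}, Corollary~\ref{cor:support} and Theorem~\ref{thm:psh} therefore pass from the groups $\cG(\lri_\ell)$ to the profinite group $\cG(\lri)$.
\end{remark}

\section{Proofs of Corollary~\ref{cor:support} and Theorem~\ref{thm:psh} (modulo Theorem~\ref{thm:mackey})}\label{sec:consequences}

By adjunction, Theorem~\ref{thm:mackey} is equivalent to the identity
\begin{equation}\label{eq:mackey}
\langle i_\mu\sigma,i_\nu\tau\rangle=\sum_{g\in L_\nu\backslash\mathcal S/L_\mu}\big\langle r_\nu({}^g\sigma),\,r_{{}^g\mu}\tau\big\rangle
\end{equation}
for all $\sigma\in\Rep(L_\mu)$ and $\tau\in\Rep(L_\nu)$. The arguments of this section are the classical ones.

\subsection{Proof of Corollary~\ref{cor:support}}
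Suppose $\bL_\mu=\bL_{\mu'}=\bL\ne\bG$, and argue by induction on $\dim\bG$. The cocharacter ${}^g\mu$ commutes with $\nu$ if and only if it factors through $\bL_\nu$, and if and only if $\nu$ factors through ${}^g\bL_\mu$. So $\mathcal S$ depends only on the two Levi subgroups. By induction, the terms of \eqref{eq:mackey} also depend only on these subgroups. Hence $\langle i_\mu\sigma,i_\mu\sigma\rangle$, $\langle i_\mu\sigma,i_{\mu'}\sigma\rangle$ and $\langle i_{\mu'}\sigma,i_{\mu'}\sigma\rangle$ are equal, and $i_\mu\sigma\cong i_{\mu'}\sigma$.

Given $\pi\in\Irr(G)$, choose $\bL_\mu$ minimal with $r_\mu\pi\ne0$. By transitivity every constituent $\sigma$ of $r_\mu\pi$ is cuspidal, and $\pi$ occurs in $i_\mu\sigma$. For cuspidal pairs $(\bL,\sigma)$ and $(\bM,\tau)$, a term of \eqref{eq:mackey} vanishes unless ${}^g\bL=\bM$. Thus $\langle i_L^G\sigma,i_M^G\tau\rangle$ is the number of cosets $Mg$ with ${}^g(\bL,\sigma)=(\bM,\tau)$. This proves the remaining assertions. \qed

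\subsection{Proof of Theorem~\ref{thm:psh}}
The product and the coproduct are positive and mutually adjoint by construction. They are associative and coassociative by transitivity. Apply Theorem~\ref{thm:mackey} to the cocharacters attached to two decompositions of $R^n$ into two summands. Summands of free $R$-modules are free, so a commuting pair of such decompositions is determined up to conjugacy by the ranks of the four intersections. The resulting formula says that the coproduct is multiplicative. Thus $\cR$ is a PSH-algebra, and its irreducible primitive elements are the cuspidal representations.

By Zelevinsky's structure theorem \cite[Chapter~I]{Zel}, a PSH-algebra is the tensor product of the subalgebras attached to its irreducible primitive elements. Each of these is isomorphic to the ring of symmetric functions, with the irreducible elements corresponding to the Schur functions. The isomorphism is unique up to transposition of partitions. \qed

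\begin{remark}
Let $c_n$ be the number of cuspidal representations of $\GL_n(R)$, and let $b_n$ be the number of conjugacy classes that contain no proper block diagonal matrix. By Theorem~\ref{thm:psh} and the Krull--Schmidt theorem, the generating function for the class numbers of the $G_n$ equals both $\prod_{n,j\geq1}(1-x^{nj})^{-c_n}$ and $\prod_{n\geq 1}(1-x^n)^{-b_n}$. Hence $b_n=\sum_{d\mid n}c_d$.
\end{remark}

\section{Clifford theory}\label{sec:clifford}

\subsection{Marked groups}
We prove \eqref{eq:mackey} in a more general form, suited to induction.

\begin{definition}
A \emph{marked group} is a triple $\sG=(\bG,Z,\psi)$. Here $Z\le H$ is a decomposed normal subgroup of $G$, and $\psi$ is a $G$-invariant linear character of $Z$ that is trivial on $Z\cap U_\mu$ for every $\mu$. We write $\Rep(\sG)$ for the category of representations of $G$ on which $Z$ acts by $\psi$.
\end{definition}

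For each $\mu$ the triple $\sG_\mu=(\bL_\mu,Z_0,\psi|_{Z_0})$ is again a marked group. The functor $r_\mu$ maps $\Rep(\sG)$ to $\Rep(\sG_\mu)$, and in this context $i_\mu$ denotes its adjoint between these categories. We say that $\sG$ \emph{satisfies the Mackey formula} if \eqref{eq:mackey} holds for all $\mu,\nu$ and all $\sigma\in\Rep(\sG_\mu)$, $\tau\in\Rep(\sG_\nu)$. Theorem~\ref{thm:mackey} is the case $Z=1$.

It is convenient to avoid choosing representatives. By a \emph{family} $\sigma$ we mean representations $\sigma_\mu\in\Rep(\sG_\mu)$, indexed by a finite $G$-stable set of cocharacters, such that ${}^g\sigma_\mu\cong\sigma_{{}^g\mu}$. Put $i(\sigma)=\bigoplus_{[\mu]}i_\mu\sigma_\mu$, where square brackets under a sum denote $G$-orbits. The Mackey formula is then the statement that for any two families
\begin{equation}\label{eq:family}
\langle i(\sigma),i(\tau)\rangle=\sum_{[\mu,\nu]}\langle r_\nu\sigma_\mu,\,r_\mu\tau_\nu\rangle,
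\end{equation}
where $(\mu,\nu)$ runs over the commuting pairs from the two index sets.

\subsection{Refinements}

\begin{definition}\label{def:refinement}
A \emph{refinement} of $\sG$ consists of a decomposed normal subgroup $K$ of $G$, with $Z\le K\le H$ and $K/\ker\psi$ abelian, together with a closed subgroup $\bG_\chi$ for each linear character $\chi$ of $K$ extending $\psi$. We require the following.
\begin{itemize}
\item[(R1)] $G_\chi$ is the stabiliser of $\chi$, and $K$ lies in the unipotent radical of $\bG_\chi$.
\item[(R2)] A cocharacter $\mu$ of $\bG$ factors through $\bG_\chi$ if and only if $\chi$ is trivial on $K_+$ and $K_-$. In this case we call $\chi$ \emph{$\mu$-admissible}.
\end{itemize}
\end{definition}

Each $\sG_\chi=(\bG_\chi,K,\chi)$ is then a marked group. Write $\pi[\chi]$ for the $\chi$-isotypic part of $\pi\in\Rep(\sG)$. By Clifford theory, $\pi\mapsto(\pi[\chi])_{[\chi]}$ is an equivalence from $\Rep(\sG)$ to $\prod_{[\chi]}\Rep(\sG_\chi)$, with inverse given by induction. In particular,
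\begin{equation}\label{eq:clifford}
\langle\pi,\pi'\rangle=\sum_{[\chi]}\langle\pi[\chi],\pi'[\chi]\rangle.
\end{equation}
If $\chi$ is $\mu$-admissible and $\sigma\in\Rep(\sG_\mu)$, we write $\sigma[\chi]$ for the $\chi|_{K_0}$-isotypic part of $\sigma$.

\begin{lemma}\label{lem:clifford}
Fix a refinement and a cocharacter $\mu$.
\begin{enumerate}
\item Restriction is a bijection from the $\mu$-admissible $\chi$ to the linear characters of $K_0$ extending $\psi|_{Z_0}$. With the groups $\bL_\mu\cap\bG_\chi$, the subgroup $K_0$ is a refinement of $\sG_\mu$.
\item If $\chi$ is $\mu$-admissible and $\pi\in\Rep(\sG)$, then $(r_\mu\pi)[\chi]\cong r_\mu(\pi[\chi])$, where the second functor is formed in $\bG_\chi$.
\item If $\chi$ is $\mu$-admissible and $\sigma\in\Rep((\sG_\chi)_\mu)$, then
\[
i_\mu\Ind_{L_\mu\cap G_\chi}^{L_\mu}\sigma\cong\Ind_{G_\chi}^G i_\mu\sigma.
\]
\end{enumerate}
\end{lemma}

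\begin{proof}
(1) We have $\ker\psi=Z_+(\ker\psi\cap Z_0)Z_-$. Comparing orders shows that the abelian group $K/\ker\psi$ is the direct product of the images of $K_+$, $K_0$ and $K_-$. The image of $Z$ lies in the middle factor, and the bijection follows. It is $L_\mu$-equivariant, which gives (R1) for $K_0$. If $\nu$ commutes with $\mu$, then
\[
K\cap U_{\pm\nu}=(K_+\cap U_{\pm\nu})(K_0\cap U_{\pm\nu})(K_-\cap U_{\pm\nu}).
\]
So a $\mu$-admissible $\chi$ is $\nu$-admissible if and only if it is trivial on $K_0\cap U_{\pm\nu}$. This is (R2) for $K_0$.

(2) Write $U=U_\mu$ and $V=V_\mu$, and let $p_\chi$ be the projection onto $\pi[\chi]$. On $\pi$ the operator $e_{K_+}e_{K_-}$ is the sum of the $p_\chi$ over the $\mu$-admissible $\chi$. Hence $e_Ue_V=\sum_\chi e_Up_\chi e_V$. The group $K_0$ commutes with $e_U$ and $e_V$, and it acts on $e_Up_\chi e_V\pi$ by $\chi$. By (1),
\[
(r_\mu\pi)[\chi]=e_Up_\chi e_V\pi.
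\]
For any subgroup $S\le G$, the operator $p_\chi e_S$ acts on $\pi[\chi]$ as a positive multiple of $e_{S\cap G_\chi}$. It follows that $p_\chi e_V\pi=e_{V\cap G_\chi}\pi[\chi]$, and that $p_\chi$ maps $e_Up_\chi e_V\pi$ onto $e_{U\cap G_\chi}e_{V\cap G_\chi}\pi[\chi]$. This map is $(L_\mu\cap G_\chi)$-equivariant. It is injective, because $\|e_Ux\|^2=(p_\chi e_Ux,x)$ for $x\in\pi[\chi]$.

(3) This is the adjoint of (2).
\end{proof}

\begin{proposition}\label{prop:step}
If every $\sG_\chi$ satisfies the Mackey formula, then so does $\sG$.
\end{proposition}

\begin{proof}
A family $\sigma$ for $\sG$ gives a family $\sigma[\chi]=(\sigma_\mu[\chi])$ for $\sG_\chi$, indexed by those $\mu$ for which $\chi$ is $\mu$-admissible. Apply \eqref{eq:clifford} to $\sG_\mu$ and use Lemma~\ref{lem:clifford}. For every $\pi\in\Rep(\sG)$ this gives
\[
\langle i(\sigma),\pi\rangle=\sum_{[\mu]}\langle\sigma_\mu,r_\mu\pi\rangle=\sum_{[\chi,\mu]}\big\langle\sigma_\mu[\chi],r_\mu(\pi[\chi])\big\rangle=\sum_{[\chi]}\big\langle i(\sigma[\chi]),\pi[\chi]\big\rangle.
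\]
Thus $i(\sigma)[\chi]\cong i(\sigma[\chi])$, and the left side of \eqref{eq:family} equals
\[
\sum_{[\chi]}\big\langle i(\sigma[\chi]),i(\tau[\chi])\big\rangle.
\]
Now let $\mu$ and $\nu$ commute. By Lemma~\ref{lem:clifford}(1), used twice, the extensions of $\psi$ to $K\cap L_\mu\cap L_\nu$ are the restrictions of the $\chi$ that are both $\mu$- and $\nu$-admissible, and distinct $\chi$ have distinct restrictions. Apply \eqref{eq:clifford} to $L_\mu\cap L_\nu$, and Lemma~\ref{lem:clifford}(2) to $\sG_\mu$ and to $\sG_\nu$. The right side of \eqref{eq:family} becomes
\[
\sum_{[\chi,\mu,\nu]}\big\langle r_\nu(\sigma_\mu[\chi]),\,r_\mu(\tau_\nu[\chi])\big\rangle,
\]
where $\mu$ and $\nu$ commute and factor through $\bG_\chi$. For each $\chi$, the sum over the $G_\chi$-orbits of $(\mu,\nu)$ is the right side of \eqref{eq:family} for $\sG_\chi$. So the two sides agree.
\end{proof}

\section{The Heisenberg case}\label{sec:heis}

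A marked group $\sG=(\bG,Z,\psi)$ is \emph{of Heisenberg type} if $A=H/Z$ is abelian and the pairing $(x,y)\mapsto\psi([x,y])$ on $A$ is non-degenerate. We assume this throughout the section. Then $H$ has a unique irreducible representation $\theta$ on which $Z$ acts by $\psi$. It is $G$-invariant, it has degree $|A|^{1/2}$, and its character vanishes off $Z$.

\subsection{Lifting the unipotent subgroups}
Fix $\mu$. Comparing orders gives $A=A_+\times A_0\times A_-$, where $A_*=H_*/Z_*$. Since $[H_\pm,H_\pm H_0]\subset Z_\pm\subset\ker\psi$, the group $A_\pm$ is orthogonal to $A_\pm A_0$. So the pairing is perfect on $A_+\times A_-$ and non-degenerate on $A_0$. In particular $\sG_\mu$ is of Heisenberg type.

The space $\theta_\mu=\theta^{H_+}$ has dimension $\dim\theta/|A_+|=|A_0|^{1/2}$, so it is the irreducible representation of $H_0$ attached to $\sG_\mu$. If $v\in H_-\smallsetminus Z$, then $H_+$ acts on $\theta(v)\theta_\mu$ by a non-trivial character. Hence
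\begin{equation}\label{eq:orthogonal}
\theta(v)\theta_\mu\perp\theta_\mu\qquad(v\in H_-\smallsetminus Z).
\end{equation}

A \emph{lift} of $g\in G$ is a unitary operator $a$ on $\theta$ with $a\theta(h)a^{-1}=\theta(ghg^{-1})$ for all $h\in H$. Lifts exist and are unique up to scalars. A lift of an element of $P_\mu$ preserves $\theta_\mu$. If $u\in U_\mu$, then $[u,H_0]\subset H_+$, so a lift of $u$ acts on $\theta_\mu$ by a scalar. Let $\theta^\mu(u)$ be the lift that acts on $\theta_\mu$ as the identity. For $u\in H_+$ it equals $\theta(u)$. We obtain an extension $\theta^\mu$ of $\theta$ to $HU_\mu$.

Conjugating $\theta^\mu$ by $g\in G$ and a lift of $g$ gives $\theta^{{}^g\mu}$. Taking $g\in HU_\mu$ and $g\in L_\mu$, we see that $\theta^\mu$ is unchanged when $\mu$ is conjugated by $HP_\mu$.

If $\nu$ commutes with $\mu$, let $\theta_{\mu\nu}\ne0$ be the subspace of $\theta_\mu$ fixed by $H\cap L_\mu\cap U_\nu$.

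\begin{lemma}\label{lem:lifts}
\begin{enumerate}
\item If $\mu$ and $\nu$ commute, then $e_{H\cap U_\nu}$ restricts to an isomorphism $\theta_{\mu\nu}\to\theta_{\nu\mu}$. It commutes with the lifts of elements of $P_\mu\cap P_\nu$.
\item If $\mu$ and $\nu$ commute and $u\in P_\mu\cap U_\nu$, then $\theta^\nu(u)$ is the identity on $\theta_{\mu\nu}$.
\item For arbitrary $\mu$ and $\nu$, the representations $\theta^\mu$ and $\theta^\nu$ agree on $HU_\mu\cap HU_\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $0\ne x\in\theta_{\mu\nu}$. The group $H\cap L_\nu\cap U_\mu$ fixes $x$ and normalises $H\cap U_\nu$, so $e_{H\cap U_\nu}x\in\theta_{\nu\mu}$. By (P2),
\[
H\cap U_\nu=(H\cap U_\nu\cap V_\mu)(H\cap U_\nu\cap P_\mu).
\]
The second factor fixes $x$. An element of the first factor either lies in $Z$ and fixes $x$, or moves $x$ to an orthogonal vector, by \eqref{eq:orthogonal}. So $(e_{H\cap U_\nu}x,x)>0$, and the map is injective. By symmetry it is bijective. An element of $P_\mu\cap P_\nu$ normalises $H\cap U_\nu$ and the subgroups of $H$ whose fixed spaces are $\theta_{\mu\nu}$ and $\theta_{\nu\mu}$. This gives the last assertion.

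(2) The operator $\theta^\nu(u)$ is the identity on $\theta_{\nu\mu}\subset\theta_\nu$. Now apply (1).

(3) By Lemma~\ref{lem:pairs} we may assume that $\mu$ and $\nu$ commute. Then $HU_\mu\cap HU_\nu=H(U_\mu\cap U_\nu)$. For $u\in U_\mu\cap U_\nu$, both $\theta^\mu(u)$ and $\theta^\nu(u)$ are lifts of $u$ that act as the identity on $\theta_{\mu\nu}$. So they are equal.
\end{proof}

\begin{lemma}\label{lem:extension}
There is an extension $\wt\theta$ of $\theta$ to $G^\circ$ that restricts to $\theta^\mu$ on $HU_\mu$ for every $\mu$.
\end{lemma}

\begin{proof}
An invariant irreducible representation of a normal subgroup extends if it extends to the preimage of each Sylow subgroup of the quotient \cite[Corollary~11.31]{Isaacs}. For primes other than $p$ this holds because $H$ is a $p$-group \cite[Corollary~8.16]{Isaacs}. For $p$, choose $\mu$ such that $\bar U_\mu$ is a Sylow subgroup of $\bar G^\circ$, and use $\theta^\mu$.

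Let $\theta'$ be an extension to $G^\circ$. On $HU_\mu$ we have $\theta'=\eta\,\theta^\mu$ for a linear character $\eta$ of $\bar U_\mu$. Suppose that $u$ and $u'=gug^{-1}$ lie in $HU_\mu$, with $g\in G^\circ$. By Lemma~\ref{lem:lifts}(3),
\[
\theta'(u')=\theta'(g)\theta'(u)\theta'(g)^{-1}=\eta(u)\,\theta^{{}^g\mu}(u')=\eta(u)\,\theta^\mu(u').
\]
Thus $\eta(u')=\eta(u)$. By the focal subgroup theorem, $\eta$ is trivial on $\bar U_\mu\cap[\bar G^\circ,\bar G^\circ]$, so it extends to a linear character of $\bar G^\circ$. Put $\wt\theta=\eta^{-1}\theta'$. It restricts to $\theta^{{}^g\mu}$ for every $g\in G^\circ$. Every $\bar U_\nu$ lies in a conjugate of $\bar U_\mu$, so Lemma~\ref{lem:lifts}(3) completes the proof.
\end{proof}

\subsection{The Mackey formula}
Let $\wt G$ be the group of pairs $(g,a)$, where $a$ is a lift of $g\in G$, modulo the pairs $(h,\theta(h))$ with $h\in H$. It is a central extension of $\bar G$ by the unit circle. The functor $\pi\mapsto\bar\pi=\Hom_H(\theta,\pi)$ identifies $\Rep(\sG)$ with the representations of $\wt G$ on which a scalar $c$ acts by $c^{-1}$, and $\pi=\theta\otimes\bar\pi$.

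Let $\wt L_\mu$ and $\wt P_\mu$ be the preimages of $\bar L_\mu$ and $\bar P_\mu$. Restricting lifts to $\theta_\mu$ identifies $\wt L_\mu$ with the analogous extension for $\sG_\mu$. The pairs $(u,\theta^\mu(u))$ form a subgroup $\wt U_\mu\cong\bar U_\mu$, and $\wt P_\mu=\wt L_\mu\ltimes\wt U_\mu$. By Harish-Chandra induction for $\wt G$ we mean inflation from $\wt L_\mu$ to $\wt P_\mu$ followed by induction.

\begin{proposition}\label{prop:heis}
Let $\sG$ be of Heisenberg type.
\begin{enumerate}
\item For $\pi\in\Rep(\sG)$ we have $r_\mu\pi=\theta_\mu\otimes\bar\pi^{\wt U_\mu}$. Hence $i_\mu$ corresponds to Harish-Chandra induction for $\wt G$.
\item $\sG$ satisfies the Mackey formula.
\item For $0\neq\sigma\in\Rep(\sG_\mu)$,
\[
\frac{|G|}{\dim i_\mu\sigma}=|U_\mu|\,|Z\cap V_\mu|\,\frac{|L_\mu|}{\dim\sigma}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Lemma~\ref{lem:extension}, the restriction of $\pi$ to $G^\circ$ is $\wt\theta\otimes\bar\pi$, where $\bar\pi$ is now an ordinary representation of $\bar G^\circ$. Since $e_{U_\mu}=e_{U_\mu}e_{H_+}$ and $U_\mu$ acts trivially on $\theta_\mu$, the idempotent $e_{U_\mu}$ acts as $e_{H_+}\otimes e_{\bar U_\mu}$. The same holds for $V_\mu$. Lemma~\ref{lem:lifts}(1), applied to the pair $(-\mu,\mu)$, gives $e_{H_+}e_{H_-}\theta=\theta_\mu$. For the finite reductive group $\bar G^\circ$, the theorem of Howlett and Lehrer \cite{HL} says that $e_{\bar U_\mu}$ maps $\bar\pi^{\bar V_\mu}$ bijectively onto $\bar\pi^{\bar U_\mu}$. This proves (1).

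(2) By (1) and Mackey's intertwining theorem,
\[
\langle i_\mu\sigma,i_\nu\tau\rangle=\sum_{g\in\bar P_\nu\backslash\bar G/\bar P_\mu}\dim\Hom_{{}^g\wt P_\mu\cap\wt P_\nu}({}^g\bar\sigma,\bar\tau).
\]
By Lemma~\ref{lem:pairs} this sum has the same index set as \eqref{eq:mackey}. Replacing $\mu$ by ${}^g\mu$, it suffices to compare the terms for $g=1$ when $\mu$ and $\nu$ commute. By \eqref{eq:intersection} and Lemma~\ref{lem:lifts}(3),
\[
\wt P_\mu\cap\wt P_\nu=(\wt L_\mu\cap\wt L_\nu)(\wt L_\mu\cap\wt U_\nu)(\wt U_\mu\cap\wt L_\nu)(\wt U_\mu\cap\wt U_\nu).
\]
The second factor acts trivially on $\bar\tau$, the third on $\bar\sigma$, and the fourth on both. So the term is
\[
\dim\Hom_{\wt L_\mu\cap\wt L_\nu}\big(\bar\sigma^{\wt L_\mu\cap\wt U_\nu},\ \bar\tau^{\wt U_\mu\cap\wt L_\nu}\big).
\]
By Lemma~\ref{lem:lifts}(2), $\wt L_\mu\cap\wt U_\nu$ is the subgroup that the construction above attaches to $\nu$ in $\sG_\mu$. Applying (1) to $\sG_\mu$, and symmetrically to $\sG_\nu$, gives
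\[
r_\nu\sigma=\theta_{\mu\nu}\otimes\bar\sigma^{\wt L_\mu\cap\wt U_\nu},\qquad r_\mu\tau=\theta_{\nu\mu}\otimes\bar\tau^{\wt U_\mu\cap\wt L_\nu}.
\]
Lemma~\ref{lem:lifts}(1) identifies $\theta_{\mu\nu}$ with $\theta_{\nu\mu}$, compatibly with all lifts of $L_\mu\cap L_\nu$. Hence the term equals $\langle r_\nu\sigma,r_\mu\tau\rangle$.

(3) By (1), $\dim i_\mu\sigma=[\bar G:\bar P_\mu]\,|A_+|\dim\sigma$. On the other hand $[G:L_\mu]=[\bar G:\bar P_\mu]\,|U_\mu|\,|H_-|$ and $|H_-|=|A_+|\,|Z_-|$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:mackey} and~\ref{thm:reduction}}\label{sec:reduction}

It remains to show that finitely many rounds of refinement lead from $(\bG,1,1)$ to marked groups of Heisenberg type. The difficulty is to keep the stabilisers algebraic. For this we use characters that come from central extensions.

\subsection{Serre duality}
For a connected unipotent group $\bN$, the central extensions of $\bN$ by the discrete group $\mathbb Q_p/\mathbb Z_p$ are parametrised by a commutative unipotent group $\bN^*$. They are the same as the multiplicative local systems on $\bN$. We fix an embedding $\mathbb Q_p/\mathbb Z_p\subset\mathbb C^\times$ and use the following results from \cite[\S\S5, 7 and Appendix~A]{Boy}.
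\begin{itemize}
\item[(D1)] The group $\bN^*$ is contravariant in $\bN$, also for algebraic families of homomorphisms. If $\bN'/\bN$ is a quotient of connected unipotent groups, the kernel of $\bN'^*\to\bN^*$ is $(\bN'/\bN)^*$.
\item[(D2)] An element $\cL\in\bN^*(k)$ defines a linear character $\psi_\cL\colon x\mapsto\wt x^{-1}\mathrm{Fr}(\wt x)$ of $N$, where $\wt x$ lifts $x$. The homomorphism $\cL\mapsto\psi_\cL$ is injective. If $\bN$ is commutative, then $\bN^*$ is connected and this homomorphism is bijective.
\item[(D3)] Let $\bN\le\bN'$ be connected normal subgroups of a connected unipotent group $\bH$ with $[\bH,\bN']\subset\bN$, and let $\cL\in\bN^*$ be fixed by $\bH$. Pulling $\cL$ back along the maps $y\mapsto[x,y]$ defines a homomorphism $\varphi\colon\bH/\bN\to(\bN'/\bN)^*$. If $\varphi$ vanishes on $\bN'/\bN$, then $\cL$ extends to $\bN'$ over $\bar k$.
\end{itemize}

\begin{lemma}\label{lem:fixed}
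Let $\bN$ be a connected normal unipotent subgroup of $\bG$ and let $\cL\in\bN^*(k)$. A cocharacter $\mu$ fixes $\cL$ if and only if $\psi_\cL$ is trivial on $N_+$ and $N_-$.
\end{lemma}

\begin{proof}
The action of $\mathbb G_m$ on $\bN_+$ through $\mu$ extends to the monoid $\mathbb A^1$, with $0$ acting as the trivial endomorphism. Pulling back $\cL|_{\bN_+}$ gives a morphism $\mathbb A^1\to(\bN_+)^*$ that vanishes at $0$. If $\mu$ fixes $\cL$, this morphism is constant, so $\cL|_{\bN_+}$ is trivial. The same holds for $\bN_-$.

Conversely, suppose that $\psi_\cL$ is trivial on $N_\pm$. By (D2), $\cL$ is trivial on $\bN_\pm$. So for each $t$, the extension $\mu(t)^*\cL-\cL$ splits over each of $\bN_+$, $\bN_0$ and $\bN_-$. By (P2) it has a section as a covering of varieties. Since $\bN$ is connected, it splits.
\end{proof}

Thus if $\bG$ fixes $\cL$, then $(\bG,N,\psi_\cL)$ is a marked group. We call such marked groups \emph{algebraic}.

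\begin{proposition}\label{prop:reduction}
An algebraic marked group $(\bG,N,\psi_\cL)$ has a refinement in which either
\begin{itemize}
\item[(a)] every $\sG_\chi$ is algebraic, with a smaller value of $\dim\bG/\bN$; or
\item[(b)] every $\sG_\chi$ is of Heisenberg type.
\end{itemize}
\end{proposition}

\begin{proof}
Write $\psi=\psi_\cL$. Suppose first that there is a connected subgroup $\bN\subsetneq\bN'\le\bH$, normal in $\bG$, such that $\bN'/\bN$ is commutative and $\cL$ extends to $\bN'$ over $\bar k$. The extensions form a torsor under the connected group $(\bN'/\bN)^*$. By Lang's theorem one of them is defined over $k$. So $\psi$ extends to a linear character of $K=N'$, and $K/\ker\psi$ is abelian. By (D1) and (D2), every extension $\chi$ of $\psi$ equals $\psi_{\cL'}$ for a unique $\cL'\in\bN'^*(k)$.

Let $\bG_\chi$ be the stabiliser of $\cL'$. It is closed by (D1), and it contains $\bN'$. Condition (R1) follows from the injectivity in (D2), and (R2) is Lemma~\ref{lem:fixed}. We are in case (a).

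Now suppose that there is no such $\bN'$. Then $\bH/\bN$ is commutative. Otherwise, let $\bN'/\bN$ be the last non-trivial term of its lower central series. The homomorphism $\varphi$ of (D3) has a commutative target, so it vanishes on the derived group of $\bH/\bN$, which contains $\bN'/\bN$. Then $\cL$ extends to $\bN'$, a contradiction.

We therefore have a $\bG$-equivariant homomorphism $\varphi\colon\bH/\bN\to(\bH/\bN)^*$. Its kernel is finite, since otherwise (D3) would apply to the preimage of $(\ker\varphi)^\circ$. Let $K$ be the preimage in $H$ of $(\ker\varphi)(k)$. By (D2), $K/N$ is the radical of the pairing $\psi([x,y])$ on $H/N$. In particular $K/\ker\psi$ is abelian.

The connected group $\bG^\circ$ centralises the finite group $\ker\varphi$. Hence $K=NK_0$ for every $\mu$. It follows that $K$ is decomposed with $K_\pm=N_\pm$, so that every extension $\chi$ of $\psi$ to $K$ is trivial on $K_\pm$.

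Since $G^\circ$ fixes $\psi$ and acts trivially on $K/N$, it acts on the set of extensions by translations, through a homomorphism to the $p$-group $\Hom(K/N,\mathbb C^\times)$. This homomorphism is trivial on $H$ by the choice of $K$. It is trivial on each $U_\mu$, because $[U_\mu,K_0]\subset N_+$. By (P3) it is trivial. Thus $G^\circ$ fixes every $\chi$. Let $\bG_\chi$ be the subgroup generated by $\bG^\circ$ and the stabiliser of $\chi$ in $G$. Then (R1) and (R2) hold, and $(\bG_\chi,K,\chi)$ is of Heisenberg type. We are in case (b).
\end{proof}

\subsection{Conclusion}
Start from the algebraic marked group $(\bG,1,1)$ and apply Proposition~\ref{prop:reduction} repeatedly. This produces a finite tree of refinements whose leaves are of Heisenberg type. The leaves satisfy the Mackey formula by Proposition~\ref{prop:heis}(2). By Proposition~\ref{prop:step}, so does the root. This proves Theorem~\ref{thm:mackey}.

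For Theorem~\ref{thm:reduction}, keep one character $\chi$ from each orbit at each step. Let $\bG_t$ be the groups at the remaining leaves, and let $\theta_t$ be their Heisenberg representations. Part (1) is Clifford theory, with $\alpha_t$ the cocycle defined by $\wt G_t$. Part (2) is Lemma~\ref{lem:extension}. Part (3) follows from Lemma~\ref{lem:clifford}(3) and Proposition~\ref{prop:heis}(1). The assertion about $\GL_n(R)$ is proved in \S\ref{subsec:rings}. \qed

\section{General linear groups and proof of Theorem~\ref{thm:degrees}}\label{sec:GL}

\subsection{Refinements for unit groups}\label{subsec:rings}
Let $B$ be a finite $R$-algebra with Jacobson radical $J$. Its unit group is the group of $k$-points of the connected group
\[
\bB^\times\colon k'\longmapsto\big(B\otimes_{W(k)}W(k')\big)^\times,
\]
where $W$ denotes Witt vectors. Here $H=1+J$, and $\bar G=(B/J)^\times$ is a product of general linear groups over finite extensions of $k$. A complete set of orthogonal primitive idempotents gives a maximal split torus. So by (P3) every cocharacter has the form $t\mapsto\sum_i[t^{w_i}]e_i$, where the $w_i$ are distinct, the $e_i$ are orthogonal idempotents with sum $1$, and the brackets denote Teichm\"uller representatives. Such a cocharacter factors through the unit group of a subalgebra if and only if the subalgebra contains all the $e_i$. For every ideal $I\subset J$ the group $1+I$ is decomposed, by (P2).

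Given a linear character $\chi$ of $1+I$, put
\[
\{a,y\}=\chi(1+ay)\,\chi(1+ya)^{-1}
\]
whenever $ay,ya\in I$. This is a variant of the Dennis--Stein symbol. Whenever the terms are defined,
\begin{equation}\label{eq:symbols}
\{ab,y\}=\{a,by\}\{b,ya\},\qquad\{a,y\}\{b,y\}=\{a+b+ayb,\,y\}.
\end{equation}
The first identity is a telescoping product. The second follows by expanding $(1+ay)(1+by)$ and $(1+ya)(1+yb)$. Let
\[
B_\chi=\{a\in B\mid\{a,y\}=1\text{ for all }y\in I\}.
\]

\begin{lemma}\label{lem:subring}
$B_\chi$ is an $R$-subalgebra containing $I$, and $B_\chi^\times$ is the stabiliser of $\chi$ in $B^\times$. A cocharacter factors through $\bB_\chi^\times$ if and only if $\chi$ is trivial on $(1+I)_\pm$.
\end{lemma}

\begin{proof}
The set $B_\chi$ contains the centre of $B$, and it is closed under products by \eqref{eq:symbols}. For a unit $g$ we have $1+gy=g(1+yg)g^{-1}$, so $g\in B_\chi$ if and only if $g$ fixes $\chi$. In particular $1+I\subset B_\chi$. Given $a,b\in B_\chi$ and $y\in I$, put $b'=(1+ay)^{-1}b\in B_\chi$. Then $a+b'+ayb'=a+b$, so $\{a+b,y\}=\{a,y\}\{b',y\}=1$. This proves the first two assertions.

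Let $e$ be an idempotent and $e'=1-e$. If $e\in B_\chi$, then taking $y\in eIe'$ and $y\in e'Ie$ shows that $\chi$ is trivial on $1+eIe'$ and on $1+e'Ie$. The converse follows from
\[
1+ey=(1+eye')(1+eye),\qquad 1+ye=(1+eye)(1+e'ye).
\]
The groups $1+e_iIe_j$ with $i\ne j$ generate the same subgroup as $(1+I)_+$ and $(1+I)_-$. This gives the last assertion.
\end{proof}

So if $\psi$ is a linear character of $1+I$ with $B_\psi=B$, then $(\bB^\times,1+I,\psi)$ is a marked group.

\begin{lemma}\label{lem:ringstep}
If this marked group is not of Heisenberg type, then there is an ideal $I\subsetneq I'\subset J$ such that $(1+I')/\ker\psi$ is abelian. If it is of Heisenberg type and $J^2\subset I$, then $\dim\theta$ is a power of $q$. Moreover, such an ideal $I'$ exists whenever $J^2\not\subset I$.
\end{lemma}

\begin{proof}
Form the symbols with $\psi$. Let $I'$ be an ideal with $I\subset I'\subset J$ and $JI'+I'J\subset I$. We claim that
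\begin{equation}\label{eq:commutator}
\psi([1+a,1+y])=\{a,y\}\qquad(a\in J,\ y\in I').
\end{equation}
Put $z=y(1+a)^{-1}$ and $u=(1+z)^{-1}$. Then
\[
(1+a)(1+y)(1+a)^{-1}=(1+azu)(1+z),\qquad 1+y=(1+zau)(1+z).
\]
Since $za\in I$ and $B_\psi=B$, we have $\psi(1+zau)=\psi(1+uza)=\psi(1+zua)$. So the left side of \eqref{eq:commutator} equals $\{a,zu\}$. The map $y\mapsto zu$ permutes $I'$ and is the identity modulo $I$, while the left side depends only on $y$ modulo $I$. This proves the claim.

Suppose $J^2\not\subset I$. Take $I'=I+J^c$, where $c\ge2$ is maximal with $J^c\not\subset I$. For $a,b\in J$ and $y\in I'$ the elements $by$ and $ya$ lie in $I$, so $\{ab,y\}=1$ by \eqref{eq:symbols}. The elements $1+ab$ generate $1+J^2$, as one sees from the filtration by powers of $J$. By \eqref{eq:commutator}, $1+J^2$ centralises $1+I'$ modulo $\ker\psi$. Hence $(1+I')/\ker\psi$ is abelian.

Suppose $J^2\subset I$. By \eqref{eq:commutator} the commutator pairing on $J/I$ is $\{a,y\}$. By \eqref{eq:symbols}, for $a,y\in J$ and $b\in B$,
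\[
\{ab,y\}=\{a,by\},\qquad\{ba,y\}=\{a,yb\}.
\]
So the radical of the pairing is an ideal $I'$. If $I'\ne I$, it has the required property. Otherwise the marked group is of Heisenberg type. In that case the displayed identities show that the pairing comes from a non-degenerate $k$-bilinear form on the $k$-vector space $J/I$. The form is alternating, since $\{by,y\}=1$ for $b\in R$. Thus $\dim\theta=|J/I|^{1/2}$ is a power of $q$.
\end{proof}

By Lemma~\ref{lem:subring}, an ideal $I'$ as in Lemma~\ref{lem:ringstep} gives a refinement $K=1+I'$, with $\bG_\chi=\bB_\chi^\times$. The marked groups $\sG_\chi$ are of the same kind, and $|B_\chi/I'|<|B/I|$. Starting from $B=\Mat_n(R)$ and $I=0$, and refining for as long as possible, we obtain a finite tree whose leaves are of Heisenberg type with $J^2\subset I$. The groups at the leaves are connected, so their cocycles are trivial by Lemma~\ref{lem:extension}. This completes the proof of Theorem~\ref{thm:reduction}. It also proves Theorems~\ref{thm:mackey} and~\ref{thm:psh} for $\GL_n(R)$ without the use of (D1)--(D3).

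\subsection{Proof of Theorem~\ref{thm:degrees}}
Let $G=G_n$, and let $L=L_\mu=G_{n_1}\times\cdots\times G_{n_r}$ be the block diagonal subgroup given by idempotents $e_1,\dots,e_r$. Take $U_\mu$ upper triangular, and let $\tau=\pi_1\otimes\cdots\otimes\pi_r\in\Irr(L)$.

Follow $\tau$ down the tree of \S\ref{subsec:rings}. At each step choose a $\mu$-admissible $\chi$ with $\tau[\chi]\ne0$, which is possible by Lemma~\ref{lem:clifford}(1), and replace $\tau$ by $\tau[\chi]$. We arrive at a leaf $(\bB^\times,1+I,\psi)$ with all $e_j\in B$.

Let $M=L_\nu$ be a Levi subgroup obtained from $L$ by merging blocks. Then $\nu$ can be chosen to factor through $\bB^\times$. By Lemma~\ref{lem:clifford}(1), our chain of refinements restricts to a chain for $M$, which again ends in Heisenberg type.

\smallskip

(1) The ratio of the group order to the degree is preserved by induction. So Lemma~\ref{lem:clifford}(3) and Proposition~\ref{prop:heis}(3) give
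\[
\frac{|G|}{\dim i_L^G\tau}=\frac{|L|}{\dim\tau}\prod_{i<j}|e_iBe_j|\,|e_jIe_i|.
\]
Apply the same formula to the group $M$ that merges only the blocks $i$ and $j$. It shows that the factor $|e_iBe_j|\,|e_jIe_i|$ equals
\[
[G_{n_i+n_j}:G_{n_i}\times G_{n_j}]\,\frac{\dim\pi_i\,\dim\pi_j}{\dim(\pi_i\circ\pi_j)}.
\]
So this factor depends only on $\pi_i$ and $\pi_j$. It is the order of an $R$-module, hence a power $q^{\delta(\pi_i,\pi_j)}$ of $q$.

\smallskip

(2) From now on the $\pi_j=\rho_j$ are cuspidal, and are ordered so that isomorphic ones are adjacent. We consider only the groups $M=L_\nu$ that merge adjacent blocks, with $U_\nu$ upper triangular. Fix $\wt\theta$ as in Lemma~\ref{lem:extension} for $B^\times$. Let $\bar M$ be the image of $M\cap B^\times$ in $(B/J)^\times$, and define
\[
\Phi_M\colon\Rep(\bar M)\longrightarrow\Rep(M),\qquad\Phi_M(\bar\pi)=\Ind_{M\cap B^\times}^M(\wt\theta_\nu\otimes\bar\pi),
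\]
where $\wt\theta_\nu$ is the representation of $M\cap B^\times$ on $\theta_\nu$. Each $\Phi_M$ is fully faithful, preserves irreducibility, and multiplies degrees by a constant. By Lemmas~\ref{lem:clifford}(3) and~\ref{lem:lifts}(2) and Proposition~\ref{prop:heis}(1), these functors carry Harish-Chandra induction from $\bar M$ to $\bar M'$ to the functor $i_M^{M'}$.

We have $\tau=\Phi_L(\bar\rho_1\otimes\cdots\otimes\bar\rho_r)$, where $\bar\rho_j$ is an irreducible representation of the unit group of $\bar e_j(B/J)\bar e_j$. By Lemma~\ref{lem:clifford}(2) and Proposition~\ref{prop:heis}(1), the cuspidality of $\rho_j$ forces the Harish-Chandra restriction of $\bar\rho_j$ to vanish for every proper idempotent of $e_jBe_j$. Idempotents lift modulo $J$. Therefore $\bar e_j(B/J)\bar e_j$ is a simple algebra $\Mat_{d_j}(k_j)$, and $\bar\rho_j$ is cuspidal.

Put $Q_j=|k_j|^{d_j}$. A cuspidal representation of $\GL_d(k')$ satisfies
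\[
|\GL_d(k')|/\dim\bar\rho=|k'|^{\binom d2}\big(|k'|^d-1\big).
\]
Our chain restricts to a chain for $G_{n_j}$ that ends in $e_jBe_j$. With Lemma~\ref{lem:ringstep}, this shows that $|G_{n_j}|/\dim\rho_j$ is $Q_j-1$ times a power of $q$. In particular $Q_j=Q_{\rho_j}$ depends only on $\rho_j$. The field with $Q_j$ elements embeds in $\Mat_{d_j}(k_j)$ as a $k$-algebra. Being separable, it lifts to a unital action of its Witt vectors on $R^{n_j}$, and so it acts on $k^{n_j}$. Hence its degree over $k$ divides $n_j$.

Call $i$ and $j$ \emph{linked} if $\bar e_i$ and $\bar e_j$ lie in the same simple factor of $B/J$ and $\bar\rho_i\cong\bar\rho_j$. Suppose $\rho_j\cong\rho_{j+1}$. Then $\rho_j\circ\rho_{j+1}$ is reducible by Corollary~\ref{cor:support}, so $j$ and $j+1$ are linked. Over a finite field the two constituents of $\bar\rho_j\circ\bar\rho_j$ have degrees in the ratio $1:Q_j$. So the same holds for $\rho_j\circ\rho_j$. This proves (2).

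\smallskip

(3) We have just seen that $\rho_i\cong\rho_j$ implies that $i$ and $j$ are linked. The dimension of $\End(i_L^G\tau)$ is the product of the factorials of the sizes of the isomorphism classes. By full faithfulness it is also the product of the factorials of the sizes of the linkage classes. So the two partitions of $\{1,\dots,r\}$ coincide. Thus the constituents $\bar\pi_\lambda$ of the representation induced from $\bigotimes_j\bar\rho_j$ are labelled by the same functions $\lambda$ as the constituents $\pi_\lambda$ of $i_L^G\tau$.

We claim that $\Phi_G(\bar\pi_\lambda)=\pi_\lambda$. Let $M$ merge only blocks carrying isomorphic $\rho_j$. In the ring of symmetric functions, $s_{(m)}$ is the only constituent of $s_{(1)}^m$ that does not occur in $s_{(1,1)}s_{(1)}^{m-2}$. So the constituent of $i_L^M\tau$ labelled by one-row partitions is the only one that is not induced from the larger constituent of any adjacent pair $\rho\circ\rho$ inside $M$. Next, $\pi_\lambda$ is determined by its multiplicities in the representations induced to $G$ from these constituents as $M$ varies, because the Kostka matrix is invertible. Both descriptions are preserved by the functors $\Phi_M$, and the claim follows.

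Consequently $\dim\pi_\lambda/\dim i_L^G\tau$ can be computed in $(B/J)^\times$. By Green's degree formula \cite{Green,Zel} it equals
\[
\prod_\rho\frac{Q_\rho^{\,n(\lambda(\rho))}\,(Q_\rho-1)^{|\lambda(\rho)|}}{\prod_{x\in\lambda(\rho)}\big(Q_\rho^{h(x)}-1\big)}.
\]
Combining this with (1) and (2) gives (3). \qed

\begin{thebibliography}{99}

\bibitem{AKOV} N.~Avni, B.~Klopsch, U.~Onn and C.~Voll, \emph{Similarity classes of integral $\mathfrak p$-adic matrices and representation zeta functions of groups of type $A_2$}, Proc. Lond. Math. Soc. 112 (2016).

\bibitem{Borel} A.~Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.

\bibitem{Boy} M.~Boyarchenko, \emph{Characters of unipotent groups over finite fields}, Selecta Math. 16 (2010).

\bibitem{Chen} Z.~Chen, \emph{Jordan induction for $\mathrm{GL}_n(\mathcal O)$}, arXiv:2609.35393.

\bibitem{CGP} B.~Conrad, O.~Gabber and G.~Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge University Press, 2015.

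\bibitem{CMO1} T.~Crisp, E.~Meir and U.~Onn, \emph{A variant of Harish-Chandra functors}, J. Inst. Math. Jussieu 18 (2019).

\bibitem{CMO2} T.~Crisp, E.~Meir and U.~Onn, \emph{Principal series for general linear groups over finite commutative rings}, Comm. Algebra 49 (2021).

\bibitem{CMO3} T.~Crisp, E.~Meir and U.~Onn, \emph{An inductive approach to representations of general linear groups over compact discrete valuation rings}, Adv. Math. 440 (2024).

\bibitem{Dagar} P.~Dagar, \emph{Parabolically induced representations of $GL_n(O_l)$}, arXiv:2610.15762.

\bibitem{Dat} J.-F.~Dat, \emph{Finitude pour les repr\'esentations lisses de groupes $p$-adiques}, J. Inst. Math. Jussieu 8 (2009).

\bibitem{Des} T.~Deshpande, \emph{Minimal idempotents on solvable groups}, Selecta Math. 22 (2016).

\bibitem{Green} J.~A.~Green, \emph{The characters of the finite general linear groups}, Trans. Amer. Math. Soc. 80 (1955).

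\bibitem{Gre} M.~J.~Greenberg, \emph{Schemata over local rings}, Ann. of Math. 73 (1961).

\bibitem{Hal} Z.~Halasi, \emph{On the characters and commutators of finite algebra groups}, J. Algebra 275 (2004).

\bibitem{Hill} G.~Hill, \emph{Regular elements and regular characters of $\mathrm{GL}_n(\mathcal O)$}, J. Algebra 174 (1995).

\bibitem{HL} R.~B.~Howlett and G.~I.~Lehrer, \emph{On Harish-Chandra induction and restriction for modules of Levi subgroups}, J. Algebra 165 (1994).

\bibitem{Isaacs} I.~M.~Isaacs, \emph{Character theory of finite groups}, Academic Press, 1976.

\bibitem{KOS} R.~Krakovski, U.~Onn and P.~Singla, \emph{Regular characters of groups of type $A_n$ over discrete valuation rings}, J. Algebra 496 (2018).

\bibitem{LL} M.~Larsen and A.~Lubotzky, \emph{Representation growth of linear groups}, J. Eur. Math. Soc. 10 (2008).

\bibitem{Lus} G.~Lusztig, \emph{Representations of reductive groups over finite rings}, Represent. Theory 8 (2004).

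\bibitem{OPS} U.~Onn, A.~Prasad and P.~Singla, \emph{Representation zeta functions of groups of type $A_2$ in positive characteristic}, arXiv preprint, 2023.

\bibitem{SS} A.~Stasinski and S.~Stevens, \emph{The regular representations of $\mathrm{GL}_N$ over finite local principal ideal rings}, Bull. Lond. Math. Soc. 49 (2017).

\bibitem{Zel} A.~V.~Zelevinsky, \emph{Representations of finite classical groups: a Hopf algebra approach}, Lecture Notes in Math. 869, Springer, 1981.

\end{thebibliography}

\end{document}
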